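\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title{Peakon resolution for the $r$-Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $r$-Camassa--Holm equation of Cotter, Holm and Pryer is the geodesic equation of the right-invariant $W^{1,r}$-Finsler metric on the diffeomorphisms of the line. We prove, for all $1<r<\infty$, that every solution whose momentum is a finite nonnegative measure decomposes as $t\to\infty$, strongly in $W^{1,r}$, into a train of peakons. The number of peakons equals the number of points in the support of the initial momentum, so smooth data emit infinitely many. For this class of data, this answers the question of Cotter, Holm and Pryer whether singular solutions emerge from smooth ones. We also construct such solutions globally in time, and prove their uniqueness for $r\le2$. For $r=2$ the resolution was known from inverse spectral theory. We show that all other exponents are of a different nature: for every $r\neq2$ there are inelastic collisions of three peakons.
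\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Arnold's description of an ideal fluid as a geodesic flow on a diffeomorphism group \cite{Arn} has two well-known one-dimensional counterparts. The right-invariant $H^1$-metric leads to the Camassa--Holm equation \cite{CH,Mis}, and its homogeneous part leads to the Hunter--Saxton equation. Both are integrable. Replacing the exponent $2$ by $r\in(1,\infty)$ produces Finsler metrics, and one would like to know how much of the dynamics survives. For the homogeneous metric on the line, whose geodesic equation is the $r$-Hunter--Saxton equation of \cite{CDP}, Bauer, Lu and Maor \cite{BLM} gave a complete answer: the map $\varphi\mapsto r(\varphi_x^{1/r}-1)$ turns geodesics into straight lines. See \cite{BLLM} for the related geometry of densities.

This article concerns the full $W^{1,r}$-metric, with Lagrangian and momentum
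\[
\ell(u)=\frac1r\int_\RR\Big(|u|^r+\frac{|u_x|^r}{r-1}\Big)dx,\qquad
m=|u|^{r-2}u-\frac{(|u_x|^{r-2}u_x)_x}{r-1}.
\]
Its geodesic equation $m_t+(um)_x+u_xm=0$ is the $r$-Camassa--Holm equation ($r$-CH) of Cotter, Holm and Pryer \cite{CHP}. We use its conservative form
\begin{equation}\label{eq:rCH}
m_t+(um+K)_x=0,\qquad K=\tfrac1r\big(|u|^r-|u_x|^r\big).
\end{equation}
For every $r$ it is solved by the \emph{peakons} $ce^{-|x-ct|}$. In \cite{CHP}, multi-peakon solutions were constructed and simulated for $r\ge2$, and it was asked whether they emerge from smooth initial conditions.

For $r=2$ this is well understood. Constantin and Molinet \cite{CM} proved global well-posedness when $m$ is a finite nonnegative measure. Peakons are orbitally stable \cite{CS}, and multi-peakons are explicit and scatter elastically \cite{BSS}. Eckhardt and Teschl \cite{ET} proved the resolution into peakons by inverse spectral theory. Numerical experiments suggest that the resolution does not depend on integrability \cite{FH,HS}. The closest rigorous results that avoid integrability are those of Molinet \cite{Mol1,Mol2}. He showed that localized solutions of the $b$-family with nonnegative momentum are peakons, and deduced asymptotic stability near peakons for the Camassa--Holm and Degasperis--Procesi equations. See also the recent preprint \cite{bfam} on orbital stability in the $b$-family. We are not aware of a published large-data resolution theorem for a non-integrable peakon equation. For \eqref{eq:rCH} with $r\ne2$ we know of no existence theory beyond the special solutions of \cite{CHP}.

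\subsection*{Contributions of the article}
We consider all data whose momentum is a finite nonnegative measure. Smooth examples are $\operatorname{sech}x$ and, more generally, the decaying log-concave functions with $|u_x|\le u$. No smallness and no closeness to a peakon is assumed. For every $r\in(1,\infty)$ we prove the following.
\begin{itemize}
\item Solutions exist for all time and conserve the energy. They are unique if $r\le2$ (Section~\ref{sec:ivp}).
\item Every nonzero solution satisfies
\[
\Big\|u(t)-\sum_{j=1}^{\cN}c_je^{-|\,\cdot\,-x_j(t)|}\Big\|_{W^{1,r}}\longrightarrow0\qquad(t\to\infty),
\]
with constants $c_j>0$, where $\cN\le\infty$ is the number of points in the support of the initial momentum (Theorem~\ref{thm:main}).
\item If $r\ne2$, a collision of three peakons can change their speeds (Theorem~\ref{thm:inelastic}). In this sense the Camassa--Holm equation is the only integrable member of the family.
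\end{itemize}
Momenta that change sign are not treated, and uniqueness for $r>2$ remains open. The resolution theorem does not need uniqueness, since it applies to every solution.

For $r\neq2$ the velocity is recovered from the momentum through a nonlinear, degenerate elliptic equation, so there is no Green's function. We replace it by a comparison principle for $\Psi=\int_x^\infty u^{r-1}$, which gives pointwise bounds on $\Psi_t$. Using $\Psi$ as a coordinate, we then extract the peakons one at a time, from the right. The main difficulty is to show that a peakon, once formed, is not slowly eroded by the rest of the solution. This is excluded by the identity \eqref{eq:lyap}, which shows that the energy ahead of a suitable level of $\Psi$ cannot decrease.

Several ingredients come from earlier work. Limit solutions and almost monotone quantities were used in this way by Martel and Merle \cite{MM}. Two ideas are Molinet's \cite{Mol1,Mol2}: exponential decay forces the support of the momentum to have a right endpoint, and the jump of $u_x$ at this endpoint is monotone. The scheme of a sequential result followed by a no-return argument is familiar from critical wave equations, see e.g.\ \cite{JL}.

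\section{The initial value problem}\label{sec:ivp}
In this section we construct solutions and collect the estimates that hold for all of them. Throughout, $r\in(1,\infty)$ is fixed, $r'=r/(r-1)$, and
\[
J(a)=\frac{|a|^{r-2}a}{r-1},\qquad v=u_x,\qquad h=\frac{|u|^r}{r'}+\frac{|v|^r}{r},\qquad H=\int_\RR h\,dx .
\]

\subsection{Velocities with nonnegative momentum}
Let $\cP$ be the set of $u\in W^{1,r}(\RR)$ whose momentum $m$ is a finite nonnegative measure. We call $M=m(\RR)$ the \emph{mass} and $H$ the \emph{energy}. Each such measure is the momentum of exactly one $u$, the maximizer of the strictly concave functional $\int w\,dm-\ell(w)$. The maximum is $H$, and $\int u\,dm=r'H$. The peakon $ce^{-|x|}$ has momentum $2J(c)\delta_0$ and energy $\frac2rc^r$.

The function $J(v)$ has locally bounded variation and jumps only downwards. We take $v$ to be right-continuous and set
\begin{gather*}
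N(x)=m((x,\infty)),\qquad \Psi(x)=\int_x^\infty u^{r-1}dy,\\
R=J(u)+J(v),\qquad L=J(u)-J(v).
\end{gather*}

\begin{lem}\label{lem:state}
Let $u\in\cP$ have mass $M>0$, and put $U=J^{-1}(M/2)$. Then $u>0$, $|v|\le u\le U$ and $N=\Psi+J(v)$. In particular $\int u^{r-1}=M$. The value $U$ is attained only by peakons. Moreover,
\begin{equation}\label{eq:derivs}
R_x=u^{r-2}(u+v)-m,\qquad L_x=m-u^{r-2}(u-v),\qquad K_x=\hat v\,m,
\end{equation}
where $\hat v(x)\in[v(x),v(x-)]$. With a constant $C=C(r)$,
\begin{gather}
0\le R\le N,\qquad \int_{(-\infty,x]}e^{C(y-x)}dm(y)\le L(x)\le M-N(x),\label{eq:RL}\\
0\le K\le\min\{uR,\ uL,\ u^{r-1}(u+v)\}.\label{eq:K}
\end{gather}
\end{lem}

\begin{proof}
Testing the equation for $u$ with $\min(u,0)$ gives $u\ge0$. The first two identities in \eqref{eq:derivs} hold where $u>0$. Suppose that $u(x_0)>0>R(x_0)$. Since $u+v$ has the sign of $R$, we get $J(v)\le R\le R(x_0)$ to the right of $x_0$, as long as $u>0$. Then $u$ reaches zero with negative slope. As $v$ cannot jump upwards, $u$ becomes negative, which is impossible. So $R\ge0$, and by reflection $L\ge0$. Hence $|v|\le u$, and therefore $u>0$ everywhere and $v\to0$ at infinity.

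Integration gives $N=\Psi+J(v)$ and
\[
R=N-\int_x^\infty u^{r-2}(u+v),\qquad L=M-N-\int_{-\infty}^xu^{r-2}(u-v).
\]
Adding these yields $2J(u)\le M$, with equality only at the crest of a peakon. By homogeneity $u^{r-2}(u-v)\le CL$, so $L_x+CL\ge m$, which completes \eqref{eq:RL}. The bounds \eqref{eq:K} follow from $K=\int_{|v|}^ua^{r-1}da$. Finally, $|v|^r/r$ is a $C^1$ function of $J(v)$ with derivative $v$. The chain rule in $BV$ \cite[Theorem~3.96]{AFP} gives the formula for $K_x$.
\end{proof}

We will often use the consequence $u(y)\le e^{|x-y|}u(x)$ of $|v|\le u$.

\begin{lem}[Comparison]\label{lem:comp}
Let $u_1,u_2\ge0$ be Lipschitz with $u_i^{r-1}\in L^1$. Put $\Psi_i=\int_x^\infty u_i^{r-1}$ and $N_i=\Psi_i+J(\partial_xu_i)$, and let $\kappa\in\RR$. If $N_1\le N_2+\kappa$ a.e.\ on an interval, and $\Psi_1\le\Psi_2+\kappa$ at its finite endpoints, then $\Psi_1\le\Psi_2+\kappa$ on the whole interval.
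\end{lem}

\begin{proof}
On a component $(a,b)$ of $\{\Psi_1>\Psi_2+\kappa\}$ the function $w=u_1-u_2$ is strictly decreasing. On the other hand $w(a)\le0\le w(b)$. At a finite endpoint this follows from the sign of $(\Psi_1-\Psi_2)_x$, and at an infinite one $w$ tends to zero.
\end{proof}

\begin{lem}[Compactness]\label{lem:cpt}
A sequence $u_n\in\cP$ of bounded mass has a subsequence that converges locally uniformly to some $u\in\cP$. Such convergence is equivalent to vague convergence of the momenta, and it implies $v_n\to v$ at every point which is not an atom of $m$. If also $M_n\to M$, then $u_n\to u$ in $W^{1,r}$.
\end{lem}

\begin{proof}
Apply the Arzel\`a--Ascoli theorem to $u_n$ and $\Psi_n$, and Helly's theorem to $N_n$. Then use $J(v_n)=N_n-\Psi_n$ and the fact that $m$ determines $u$. If the masses converge, then $u_n^{r-1}\to u^{r-1}$ in $L^1$ by Scheff\'e's lemma, and $|v_n|^r\le u_n^r\le Cu_n^{r-1}$.
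\end{proof}

\subsection{Existence and uniqueness}
A \emph{solution} on an interval $I$ is a function $u\in C(I;W^{1,r})$ with values in $\cP$ that satisfies \eqref{eq:rCH} in the sense of distributions. The flux $um+K$ has total mass at most $CH$. Testing with cut-off functions therefore shows that $M$ is constant and that
\begin{equation}\label{eq:N}
N_t+uN_x=K .
\end{equation}
The flow of $u$ consists of bi-Lipschitz maps, and we call its trajectories \emph{characteristics}. Along almost every characteristic $q$,
\begin{equation}\label{eq:char}
N(t_2,q(t_2))-N(t_1,q(t_1))=\int_{t_1}^{t_2}K(t,q(t))\,dt .
\end{equation}
Taking one-sided limits, we obtain \eqref{eq:char} for every characteristic, and also for the left limits of $N$ and $K$. If the lower order terms are dropped, \eqref{eq:char} becomes the Lagrangian form of the $r$-Hunter--Saxton equation used in \cite{BLM}. By \eqref{eq:RL} and \eqref{eq:K}, along a characteristic
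\begin{equation}\label{eq:mono}
N\ \text{and}\ e^{q}(M-N)\ \text{are nondecreasing},\qquad e^{-q}N\ \text{is nonincreasing}.
\end{equation}
If $I_t$ is an interval or a point that moves with the flow, then
\begin{equation}\label{eq:massI}
\frac{d}{dt}\,m(t,I_t)=-\int_{I_t}\hat v\,dm .
\end{equation}
Thus $\supp m$ moves with the flow. In particular, a solution that is a peakon at one time is the travelling peakon.

Solutions of bounded mass form a compact family. Indeed, the functions $t\mapsto\int\chi\,dm(t)$ are uniformly Lipschitz for each $\chi\in C_c^1$. So a subsequence converges in the sense of Lemma~\ref{lem:cpt}, locally uniformly in time. The limit satisfies \eqref{eq:rCH}, hence has constant mass, hence is continuous in $W^{1,r}$. Convergence of solutions will always have this meaning.

\begin{thm}\label{thm:exist}
For every $u_0\in\cP$ there is a solution on $\RR$ with $u(0)=u_0$. If $r\le2$, it is unique.
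\end{thm}

\begin{proof}
Let $m=\sum_{i=1}^np_i\delta_{q_i}$ with $p_i>0$ and $q_1<\dots<q_n$. Then $K$ is constant between the atoms and vanishes outside $[q_1,q_n]$. As in \cite{CHP}, equation \eqref{eq:rCH} reduces to
\[
\dot q_i=u(q_i),\qquad\dot p_i=K(q_i-)-K(q_i).
\]
The right-hand side is continuous by Lemma~\ref{lem:cpt}. The mass is conserved, $|\dot p_i|\le Up_i$, and $|\dot q_{i+1}-\dot q_i|\le U(q_{i+1}-q_i)$. Peano's theorem therefore gives a global solution. General data follow by compactness.

Now let $r\le2$, and let $u_1,u_2$ be solutions with the same data. Put $Z=N_1-N_2$, $\zeta=\Psi_1-\Psi_2$ and $w=u_1-u_2$. By \eqref{eq:N}, $\|Z(t)\|_{L^1}\le C|t|$. Since $J^{-1}$ is locally Lipschitz, $w_x=\beta(Z-\zeta)$ with $0\le\beta\le U^{2-r}$. On a component $(a,b)$ of $\{\zeta>0\}$ we have $w(a)\le0\le w(b)$, so $\int_a^b\beta\zeta\le\int_a^b\beta Z$. Treating $\{\zeta<0\}$ in the same way, we find
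\[
\|w\|_{L^\infty}\le\|w_x\|_{L^1}\le2U^{2-r}\|Z\|_{L^1}.
\]
Next,
\[
Z_t+u_1Z_x=w\,m_2+K_1-K_2,
\]
and $|K_1-K_2|\le(u_1^{r-1}+u_2^{r-1})|w|+U^{r-1}|w_x|$. So the right-hand side has total variation at most $C\|Z\|_{L^1}$. Mollify in $x$ at scale $\eps$. The commutator is $O(\eps)$ in $L^1$, because $u_1$ is Lipschitz and $Z\in BV$. Letting $\eps\to0$ gives $\|Z(t)\|_{L^1}\le C|\int_0^t\|Z\|_{L^1}|$, and so $Z=0$.
\end{proof}

\subsection{The energy balance}
From now on $u$ denotes an arbitrary nonzero solution. The energy flux involves $\nu:=\Psi_t$, which we estimate first.

\begin{prop}\label{prop:nu}
The function $\Psi$ is Lipschitz in $(t,x)$. At every point $(t,x)$ where $\nu$ exists, and for every $y>x$:
\begin{enumerate}
\item[(a)] $u^r/r'\le\nu\le2Uu^{r-1}$;
\item[(b)] $\nu\le2\eta u^{r-1}+2Uu(t,y)^{r-1}$, if $u(t,\cdot)\le\eta$ on $(-\infty,y]$;
\item[(c)] $\nu\ge\frac{r-1}{r'}\,u(t,y)\big(J(v(t,y))-\int_x^yu^{r-1}\big)$.
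\end{enumerate}
\end{prop}

\begin{proof}
For $\tau>0$, \eqref{eq:char} gives
\[
N(t,x)\le N(t+\tau,x)\le N(t,x-U\tau)+U^r\tau .
\]
By Lemma~\ref{lem:comp} the same holds for $\Psi$, which is therefore Lipschitz.

Fix $t$ and put $\nu_\tau=(\Psi(t+\tau)-\Psi(t))/\tau$. We prove the bounds for the upper and lower limits of $\nu_\tau$ as $\tau\downarrow0$, at every $x$. Functions without a time argument are taken at time $t$, and all error terms are uniform in $x$. For $A\in\RR$ define barriers $u^\pm$ by
\[
u^\pm\circ\Theta^\pm=u,\qquad\Theta^\pm(x)=x+\tau(A\mp u(x)).
\]
Then $v^\pm\circ\Theta^\pm=v/(1\mp\tau v)$ and $\Psi^\pm\circ\Theta^\pm=\Psi\pm\tau u^r/r$. Hence
\[
N^+\circ\Theta^+\ge N+\tau u^r/r,\qquad N^-\circ\Theta^-\le N .
\]
The characteristic through $(t,x)$ is at $x+\tau u(x)+o(\tau)$ at time $t+\tau$.

If $A<0$, then $\Theta^-(x)$ lies behind this characteristic, so $N^-\le N(t+\tau)$ by \eqref{eq:mono}. Lemma~\ref{lem:comp} gives $\Psi^-\le\Psi(t+\tau)$. Evaluating at $\Theta^-(x)$, we get $\nu_\tau\ge(A+u)u^{r-1}-u^r/r-o(1)$. Letting $A\uparrow0$ proves the lower bound in (a).

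Now let $u\le\eta$ on $(-\infty,y]$ and $A>2\eta$. For $x\le y$ the point $\Theta^+(x)$ lies ahead of the characteristic. Since $K\le u^r/r$, we obtain $N(t+\tau)\le N^++o(\tau)$ on $(-\infty,\Theta^+(y))$. By Lemma~\ref{lem:comp}, the function
\[
\tau^{-1}\big(\Psi(t+\tau)-\Psi^+\big)\circ\Theta^+=\nu_\tau-Au^{r-1}+u^r/r'+o(1)
\]
is bounded on $(-\infty,y]$ by the larger of $o(1)$ and its value at $y$. For $y=\infty$ and $\eta=U$ there is no boundary term, and we get the upper bound in (a). Using that bound at a finite $y$ gives (b).

For (c) let $0<k<\frac{r-1}{r'}u(y)$, and compare $(1-k\tau)^{1/(r-1)}u$ with $u(t+\tau)$. On $(-\infty,y)$ we have $(1-k\tau)N\le N(t+\tau)-k\tau N(y)$. The corresponding inequality for $\Psi$ reads $\nu_\tau(x)\ge k(N(y)-\Psi(x))$. For small $\tau$ it holds at $x=y$ by (a), since $kJ(v(y))<u(y)^r/r'$. By Lemma~\ref{lem:comp} it holds for all $x<y$.
\end{proof}

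\begin{prop}\label{prop:energy}
Every solution satisfies
\begin{equation}\label{eq:energy}
h_t+\big(u(\nu-K)\big)_x=0 .
\end{equation}
Consequently $H$ is conserved, and for $\chi\in C^1([0,M])$,
\begin{equation}\label{eq:lyap}
\frac{d}{dt}\int\chi(\Psi)\,h\,dx=-\int\chi'(\Psi)\,K\,(\nu-u^r)\,dx .
\end{equation}
\end{prop}

\begin{proof}
The function $u^r/r'$ is convex in $u^{r-1}=-\Psi_x$, with derivative $u$. So its difference quotient in time is at least $-u\,\partial_x\nu_\tau=-(u\nu_\tau)_x+v\nu_\tau$ for $\tau>0$, and at most this for $\tau<0$. In the limit,
\[
(u^r/r')_t=-(u\nu)_x+v\nu .
\]
By \eqref{eq:N}, $(\partial_t+u\partial_x)J(v)=K-\nu+u^r$. The chain rule along the Lipschitz flow gives
\[
(|v|^r/r)_t+(u|v|^r/r)_x=v(K-\nu+u^r)+v|v|^r/r=(u^{r+1}/r)_x-v\nu .
\]
The sum of the two identities is \eqref{eq:energy}. Its density and flux are bounded by $Cu^r$, so we may test it with $1$ and with the Lipschitz function $\chi(\Psi)$. The latter gives \eqref{eq:lyap}, because $h=u^r-K$.
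\end{proof}

\subsection{Propagation of momentum}
For $0<s<M$ we define the level curves $X$ and $\xi$ of $\Psi$ and $N$ by
\[
\Psi(t,X(t,s))=s,\qquad\xi(t,s)=\inf\{x:N(t,x)\le s\},
\]
and we set $X(t,0)=\infty$. The map $\xi(t,\cdot)$ pushes Lebesgue measure on $(0,M)$ forward to $m(t)$. By Proposition~\ref{prop:nu}(a),
\begin{equation}\label{eq:Xspeed}
u(t,X)/r'\le X_t\le2U .
\end{equation}
In integrated form this holds for almost every $s$, and hence for every $s$ by continuity.

The next lemma says that momentum moves slowly where $u$ is small. Put $\alpha=(r-1)/2$ and $\omega(x)=\frac\alpha2e^{-\alpha|x|}$.

\begin{lem}\label{lem:slow}
If $u(t,\cdot)\le\gamma/3$ on $[x-D,x+D]$, then $(\partial_t+\gamma\partial_x)(\omega*N)\le Ce^{-\alpha D}$ at $(t,x)$, where $C=C(r,M)$. Moreover, $N+u^{r-1}\le C\,\omega*N$ everywhere.
\end{lem}

\begin{proof}
We have $\omega*u^{r-1}=\omega*m+\omega'*J(v)\le\omega*m+\frac12\,\omega*u^{r-1}$, and so $\omega*u^{r-1}\le2\,\omega*m$. Therefore
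\[
(\omega*N)_t=\omega*(um+K)\le\gamma\,\omega*m+Ce^{-\alpha D},
\]
while $(\omega*N)_x=-\omega*m$. For the last claim, $u^{r-1}\le C\omega*u^{r-1}$ and $\omega*m\le\alpha\,\omega*N$. Also $N\le2\,\omega*N$, because $N$ is monotone.
\end{proof}

Conversely, energy behind a level forces the momentum just behind that level to move.

\begin{lem}\label{lem:drift}
Let $u$ be defined for $t\ge0$, and let $s\in[0,M)$. Assume that $u(t,X(t,s))\to0$ (no condition if $s=0$) and that $\liminf_{t\to\infty}\int_{\{\Psi>s\}}h\,dx>0$. Then there are $\eps_0,\gamma>0$ such that:
\begin{enumerate}
\item[(a)] $\xi(t,s+\eps_0)\ge\gamma t$ for large $t$;
\item[(b)] there are $t_n\to\infty$ and $y_n\le X(t_n,s)$ with $u(t_n,y_n)\ge\gamma/8$ and $\limsup N(t_n,y_n)\le s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi'$ be a continuous probability density with compact support in $(0,M)$, and let $\phi(0)=0$. Put
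\[
Y_\phi=\int\xi(t,a)\phi'(a)\,da=\int\big(\phi(N)-1_{x<0}\big)dx .
\]
By \eqref{eq:char}, $(\partial_t+u\partial_x)\phi(N)=\phi'(N)K$, so
\[
\dot Y_\phi=\int u(t,\xi(t,a))\phi'(a)\,da+\int\phi'(N)K\,dx .
\]
Let $z=X(t,s)$. By assumption $N(t,z)\to s$ and $R(t,z)\to0$, and
\[
\int_s^Mu(t,\xi(t,a))\,da=\int_{(-\infty,z]}u\,dm+o(1)=r'\int_{-\infty}^zh\,dx+o(1).
\]
Choose $\phi'$ supported in $(s+\eps_0,M)$, with $\phi'\ge1/M$ on $[s+2\eps_0,M-\eps_0]$. For small $\eps_0$ we get $\liminf\dot Y_\phi>0$. Since $\xi(t,s+\eps_0)\ge Y_\phi$, this proves (a).

For (b) let $\eps<\eps_0/2$, and choose $\phi'\le2/\eps$ supported in $(s+\eps,s+2\eps)$. Put $z'=\xi(t,s+2\eps)$ and $\eta(t)=\max_{[z',z]}u$. For large $t$, both integrals in $\dot Y_\phi$ involve only points of $[z',z]$. By \eqref{eq:K} and \eqref{eq:derivs},
\[
\int_{z'}^zK\le\eta\int_{z'}^zu^{r-2}(u+v)\le\eta\big(R(z)+N(z')-N(z)\big)\le3\eps\eta .
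\]
Thus $\dot Y_\phi\le7\eta$, whereas $Y_\phi\ge\gamma t$ by (a). Hence $\limsup\eta\ge\gamma/7$ for every $\eps$, and (b) follows.
\end{proof}

\section{Resolution into peakons}
In this section we determine the long-time behavior of all solutions.

\subsection{The resolution theorem}

\begin{thm}\label{thm:main}
Let $r\in(1,\infty)$, and let $u$ be a nonzero solution on $[0,\infty)$. Let $\cN\in\{1,2,\dots,\infty\}$ be the number of points in $\supp m(0)$. Then there are speeds $c_1\ge c_2\ge\dots>0$ and Lipschitz curves $x_1>x_2>\dots$, $\cN$ of each, such that as $t\to\infty$
\[
\dot x_j\to c_j,\qquad x_j-x_{j+1}\to\infty,
\]
and
\begin{equation}\label{eq:resolution}
\Big\|u(t)-\sum_{j=1}^{\cN}c_je^{-|\,\cdot\,-x_j(t)|}\Big\|_{W^{1,r}(\RR)}\longrightarrow0 .
\end{equation}
Moreover, $\frac2r\sum_jc_j^r=H$ and $2\sum_jJ(c_j)\le M$.
\end{thm}

\begin{rem}
If $u(0)$ is $C^1$, then $m(0)$ has no atoms and $\cN=\infty$. The symmetries $u(-t,-x)$ and $-u(t,-x)$ give the corresponding statements for $t\to-\infty$ and for nonpositive momentum. We do not claim that the speeds are distinct.
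\end{rem}

The proof occupies Sections~\ref{sec:fronts}--\ref{sec:count}.

\subsection{Solutions with a front}\label{sec:fronts}
A nonzero solution on $\RR$ \emph{has a front} if $b(t)=\sup\supp m(t)$ is finite. Then $b$ is a characteristic, and we put $p(t)=m(t,\{b(t)\})$. By \eqref{eq:char}, $\dot p=K(t,b-)\ge0$. So the limits $p_\pm=\lim_{t\to\pm\infty}p(t)$ exist.

\begin{lem}\label{lem:front}
Let $u$ have a front and mass at most $M$.
\begin{enumerate}
\item[(a)] If $p_\pm>0$, then $m(t_n,b(t_n)+\cdot)\to p_\pm\delta_0$ vaguely for some $t_n\to\pm\infty$. If $p_-=p_+>0$, then $u$ is a peakon.
\item[(b)] If $b(t)\le\gamma t+C$ for $t\le0$, where $\gamma>0$, then $p_-\ge p_\gamma$. Here $p_\gamma>0$ depends only on $\gamma$, $r$ and $M$.
\item[(c)] Some limit of translates $u(t_n+\cdot,b(t_n)+\cdot)$ has a front with $p(0)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $K(t,b-)$ is integrable, it tends to zero along some $t_n\to\pm\infty$. As $R(t,b-)=p(t)$ stays away from zero, so does $u+v$ at $b-$. Hence $L(t_n,b-)\to0$. By \eqref{eq:RL}, the momentum behind $b$ then tends to zero vaguely. If $p$ is a positive constant, then $L(t,b-)=0$ for a.e.\ $t$, and there is no momentum behind $b$.

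(b) Choose $p_\gamma$ such that $R\le p_\gamma$ implies $u+v\le\gamma/2$. Let $q<b$ be a characteristic with $N(t_2,q(t_2))\le p_\gamma$. For $t\le t_2$ we have $R\le p_\gamma$ on $(q,b)$, by \eqref{eq:RL} and \eqref{eq:mono}. Thus
\[
\frac{d}{dt}(e^b-e^q)=\int_q^b(u+v)e^x\,dx\le\frac\gamma2(e^b-e^q).
\]
For $t_1\le t_2$ this gives
\begin{equation}\label{eq:compress}
1-e^{(q-b)(t_2)}\le\big(1-e^{(q-b)(t_1)}\big)\,e^{\frac\gamma2(t_2-t_1)-b(t_2)+b(t_1)} .
\end{equation}
The right-hand side tends to zero as $t_1\to-\infty$. So no such $q$ exists, and $p(t_2)\ge p_\gamma$.

(c) We may assume $p(0)=0$. Lemma~\ref{lem:drift}(a) with $s=0$ gives $\gamma>0$ with $b(t)\ge\gamma t-C$ for $t\ge0$. Take characteristics with $q_n(0)\uparrow b(0)$ and $0<N(0,q_n(0))<p_\gamma$. If $N\le p_\gamma$ for all time along one of them, then $b-q_n\to0$ as $t\to\infty$, by \eqref{eq:compress}. Otherwise let $t_n>0$ be a time at which $N(t_n,q_n(t_n))=p_\gamma$. Then $(b-q_n)(t_n)\to0$, again by \eqref{eq:compress}. In both cases a fixed amount of momentum concentrates at the front.
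\end{proof}

\subsection{Limit solutions}
Fix $u$ as in Theorem~\ref{thm:main}, and let $t_n\to\infty$ and $y_n\in\RR$. Along a subsequence,
\[
u(t_n+\cdot,y_n+\cdot)\to\bar u,\qquad\Psi(t_n+\cdot,y_n+\cdot)\to s+\bar\Psi
\]
locally uniformly, where $\bar u$ is a solution on $\RR$. Likewise $N\to s+\bar N$ away from the atoms of $\bar m$. The number $s$ does not depend on time, because $N$ and $\bar N$ both satisfy \eqref{eq:N}. We call $\bar u$ a \emph{limit at level $s$}; thus $s$ is the mass that has escaped to the right.

Let $\Omega_s$ be the set of limits at level $s$. It is invariant under translations in time and space. If $\bar u_n\in\Omega_s$ converge and $\supp\bar m_n(0)\subset(-\infty,0]$, then the limit is in $\Omega_s$. This follows by a diagonal argument, since $\bar\Psi_n(0,0)=J(\bar u_n(0,0))$ passes to the limit.

It is convenient to use $\Psi$ as the space variable. Put
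\[
g(t,s)=J\big(u(t,X(t,s))\big),\qquad g(t,0)=g(t,M)=0 .
\]
The function $g$ is continuous and positive for $0<s<M$. It is $1$-Lipschitz in $s$, since $g_s=-v/u$. For a peakon of mass $\mu$ it is the tent
\[
\Lambda_\mu(a)=\min(a,\mu-a),\qquad0\le a\le\mu .
\]
If $\bar u\neq0$ is a limit at level $s$, then $g(t_n+t,s+a)\to\bar g(t,a)$ uniformly for $a\in[0,\bar M]$ and bounded $t$. Since $h\le Uu^{r-1}$, we also have
\begin{equation}\label{eq:thin}
\int_{\{a<\Psi<a+\eps\}}h\,dx\le U\eps .
\end{equation}

\begin{lem}\label{lem:tent}
Suppose that $t_n\to\infty$ and $g(t_n,s+\cdot)\to\Lambda_\mu$ on $[0,\mu]$, where $\mu=2J(c)>0$. Then the limit along $(t_n,X(t_n,s+\mu/2))$ is $ce^{-|x-ct|}$, at level $s$. For continuous $\chi$, at the times $t_n$,
\[
\int_{\{s<\Psi<s+\mu\}}\chi(\Psi)h\,dx\to\int_0^\mu\chi(s+a)\,J^{-1}(\Lambda_\mu(a))\,da .
\]
\end{lem}

\begin{proof}
Consider a limit $\bar u$, at level $\bar s$. The interval $(\bar s,\bar s+\bar M)$ contains $s+\mu/2$. The limit of $g(t_n,\cdot)$ is positive on this interval and vanishes at its ends. So the interval is $(s,s+\mu)$, and $\bar u$ is the peakon by Lemma~\ref{lem:state}. The integrals converge by Lemma~\ref{lem:cpt} and \eqref{eq:thin}, because $h=u^r$ for a peakon.
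\end{proof}

We say that a level $s$ is \emph{resolved} if it is the supremum of a finite or infinite sequence $0=s_0<s_1<\dots$ such that, as $t\to\infty$,
\[
g(t,s_{j-1}+\cdot)\to\Lambda_{\mu_j}\ \text{ on }[0,\mu_j],\qquad\mu_j=s_j-s_{j-1}=:2J(c_j).
\]
The level $0$ is resolved. Put $x_j(t)=X(t,s_{j-1}+\mu_j/2)$ and $x_0=\infty$. By Lemma~\ref{lem:tent}, $x_j(t+\tau)-x_j(t)\to c_j\tau$ locally uniformly in $\tau$. Since $g(t,s_j)\to0$, we have $x_j-x_{j+1}\to\infty$, and hence $c_j\ge c_{j+1}$. Finally, $g(t,s)\to0$, and conservation of energy together with \eqref{eq:thin} gives
\[
\int_{\{\Psi>s\}}h\,dx\longrightarrow H_s:=H-\frac2r\sum_jc_j^r .
\]

\subsection{Extracting the next peakon}

\begin{prop}\label{prop:next}
Let $s=s_k$ be resolved by finitely many peakons, $k\ge0$, and let $H_s>0$. Then there is $\mu>0$ such that $g(t,s+\cdot)\to\Lambda_\mu$ on $[0,\mu]$.
\end{prop}

\begin{proof}
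\emph{Step 1: a peakon appears along a sequence of times.}
Take the limit $\bar u$ along the points $(t_n,y_n)$ of Lemma~\ref{lem:drift}(b), and let $\bar s$ be its level. Then $\bar u\ne0$ and $X(t_n,s)-y_n\to\infty$, so $\bar s\ge s$. Also $\bar s+\bar N(0,x)\le s$ for $x>0$. Hence $\bar u$ lies in $\Omega_s$ and has a front.

By Lemma~\ref{lem:front}(c) and (a), $\Omega_s$ contains a peakon. Let $\mu=2J(c)$ be the largest mass of a peakon in $\Omega_s$; it is attained by the closure property of $\Omega_s$. By Lemma~\ref{lem:front}(a),
\begin{equation}\label{eq:maximal}
p_+\le\mu\quad\text{for every element of $\Omega_s$ that has a front.}
\end{equation}
Put
\[
\Delta(t)=\max_{[0,\mu]}|g(t,s+\cdot)-\Lambda_\mu|,\qquad y(t)=X(t,s+\mu/2).
\]
We know that $\liminf\Delta=0$, and we must show that $\Delta\to0$.

\emph{Step 2: the solution near the peakon.}
Let $\gamma=\min(c,c_k)/(4r')$, with $c_0=\infty$. Let $d=2+\log r'$, and let $a_1<a_2$ be the values at $-d$ and $-d-1$ of the function $\Psi$ of $ce^{-|x|}$. Thus $\mu/2<a_1<a_2<\mu$. Choose a nonincreasing $\chi\in C^1$ that equals $1$ up to $s+a_1$ and $0$ from $s+a_2$ on, and put
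\[
\cE(t)=\int\chi(\Psi)\,h\,dx .
\]
We claim that there is $D_0$ such that the following hold whenever $\delta$ is small, $t$ is large and $\Delta\le\delta$:
\begin{enumerate}
\item[(i)] $\dot y\ge2\gamma$, and $\dot x_k\ge2\gamma$ if $k\ge1$;
\item[(ii)] $u\le\gamma/3$ on $[y+D_0,x_k-D_0]$;
\item[(iii)] $\cE$ is nondecreasing.
\end{enumerate}

Claim (i) follows from \eqref{eq:Xspeed}. For (ii) put $\eps=J(\gamma/3)/2$. Since $g(t,s)\to0$, we have $u\le\gamma/3$ where $|\Psi-s|\le\eps$. On $[s+\eps,s+\mu/2]$, and on $[s-\mu_k/2,s-\eps]$ if $k\ge1$, the function $g$ is at least $\eps/2$. So these ranges of $\Psi$ occupy intervals of bounded length.

For (iii) apply Proposition~\ref{prop:nu}(c) with the right point $y(t)-1$. For the peakon $ce^{-|x|}$ and the point $-1$, the lower bound equals $\frac{c}{er'}u^{r-1}$. This is strictly larger than $u^r$ on a neighborhood of $[-d-1,-d]$. By Lemmas~\ref{lem:cpt} and~\ref{lem:tent}, the strict inequality persists for small $\delta$ and large $t$. Thus $\nu\ge u^r$ wherever $\chi'(\Psi)\neq0$, and (iii) follows from \eqref{eq:lyap}.

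Suppose now that $\limsup\Delta>0$. Fix $\delta$ so small that (i)--(iii) hold and
\[
\delta<\min\{\limsup\Delta,\ p_\gamma,\ \mu-a_2\}.
\]
There are times $\tau_n<t_n$ with $\tau_n\to\infty$ and
\[
\Delta(\tau_n)\to0,\qquad\Delta\le\delta\ \text{on }[\tau_n,t_n],\qquad\Delta(t_n)=\delta .
\]
By Lemma~\ref{lem:tent}, $t_n-\tau_n\to\infty$. From now on $\bar u\neq0$ denotes a limit along $(t_n,y(t_n))$. Its level $\bar s$ is at least $s$, because $g(t,s)\to0$. We may assume that $y(t_n+t)-y(t_n)\to\bar y(t)$. By (i), $\bar y$ has speed at least $2\gamma$ for $t\le0$.

\emph{Step 3: nothing has leaked ahead.}
We show that
\begin{equation}\label{eq:decay}
\bar s+(\omega*\bar N)(t,\bar y(t)+D)\le s+Ce^{-\alpha D}\qquad(t\le0,\ D\ge D_0).
\end{equation}
Fix $D'\ge D_0$, and put $T=t_n+t$. Follow the line $z(t')=y(T)+D-\gamma(T-t')$ backwards from $t'=T$. For large $n$ it starts to the left of $x_k-D'$. Stop at the first time $t^*$ at which $t'=\tau_n$ or $z=x_k-D'$. By (i), on $[t^*,T]$,
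\[
z-y\ge D+\gamma(T-t'),\qquad x_k-z\ge D'+\gamma(t'-t^*).
\]
Therefore (ii) and Lemma~\ref{lem:slow} give
\[
(\omega*N)(T,y(T)+D)\le(\omega*N)(t^*,z(t^*))+Ce^{-\alpha D}+Ce^{-\alpha D'} .
\]
The first term on the right has upper limit at most $s$ as $n\to\infty$. Indeed, if $t^*=\tau_n$, then $z(\tau_n)-y(\tau_n)\to\infty$, and the limit along $(\tau_n,y(\tau_n))$ is at level $s$. In the other case we use the limit around $x_k$, which has level $s_{k-1}$ and mass $\mu_k$. Letting $n\to\infty$ and then $D'\to\infty$ proves \eqref{eq:decay}. In particular $\bar s=s$.

\emph{Step 4: the limit has a front.}
By \eqref{eq:decay} and Lemma~\ref{lem:slow},
\[
\bar N+\bar u^{r-1}\le Ce^{-\alpha(x-\bar y(t))}\qquad(t\le0,\ x\ge\bar y(t)+D_0).
\]
Choose $D\ge D_0+1$ such that $\bar u\le\gamma$ for $t\le0$ and $x\ge\bar y+D-1$. Let $t_0\le0$, and let $q$ be the characteristic with $q(t_0)=\bar y(t_0)+D$. For $t\le t_0$ we have $q-\bar y\ge D+\gamma(t_0-t)$. So, as $t\to-\infty$, the point $q(t)$ converges and $\bar N(t,q(t))\to0$. Since $e^{-q}\bar N$ is nonincreasing, $\bar N(t_0,q(t_0))=0$.

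Thus $\bar u$ has a front, and $b\le\bar y+D$ for $t\le0$. Lemma~\ref{lem:front}(b) and \eqref{eq:maximal} give
\[
p_\gamma\le p_-\le p_+\le\mu .
\]

\emph{Step 5: no return.}
Apply Lemma~\ref{lem:front}(a) at $-\infty$ and take a diagonal sequence. We obtain times $t_i'\in[\tau_{n_i},t_{n_i}]$ with $g(t_i',s+\cdot)\to\Lambda_{p_-}$ on $[0,p_-]$. Since $\Delta(t_i')\le\delta$, we have $\Lambda_\mu(p_-)\le\delta$. As $p_->\delta$, this means $p_-\ge\mu-\delta>a_2$. For $p\in[a_2,\mu]$ put
\[
F(p)=H-H_s+\int_0^{a_2}\chi(s+a)\,J^{-1}(\Lambda_p(a))\,da .
\]
This function is strictly increasing. By Lemma~\ref{lem:tent}, $\cE(t_i')\to F(p_-)$ and $\cE(\tau_n)\to F(\mu)$. So (iii) forces $p_-\ge\mu$.

Hence $p_-=p_+=\mu$. By Lemma~\ref{lem:front}(a), $\bar u$ is the peakon of mass $\mu$, at level $s$. Then $\Delta(t_n)\to0$, which contradicts $\Delta(t_n)=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the value of $\cN$]
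Start from $s_0=0$ and apply Proposition~\ref{prop:next} repeatedly. If the process stops, it stops at a level $s$ with $H_s=0$. Otherwise $s=\sup s_j\le M$ is resolved, and $c_j\to0$. In that case $H_s=0$ as well. If not, Lemma~\ref{lem:drift}(a) would give $\gamma t\le\xi(t,s+\eps_0)\le x_j(t)+1$ for every $j$ and large $t$, so that $c_j\ge\gamma$ for all $j$. This proves the relations for $H$ and $M$.

Replace $x_j(t)$ by $\int_t^{t+1}x_j-c_j/2$. This changes $x_j$ by $o(1)$ and ensures $\dot x_j\to c_j$. Then replace $x_{j+1}$ by $\min(x_{j+1},x_j-1)$, successively in $j$. This alters each curve only on a bounded time interval.

For fixed $k$, the difference $u-\sum_{j\le k}c_je^{-|\cdot-x_j|}$ tends to zero in $W^{1,r}$ on bounded neighborhoods of $x_1,\dots,x_k$. The energy elsewhere is controlled by the formula for $H$. Therefore
\[
\limsup_{t\to\infty}\Big\|u-\sum_{j\le k}c_je^{-|\cdot-x_j|}\Big\|_{W^{1,r}}^r\le C\sum_{j>k}c_j^r .
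\]
The tail $\sum_{j>k}c_je^{-|\cdot-x_j|}$ obeys the same bound by H\"older's inequality, because $x_j-x_{j+1}\ge1$. This proves \eqref{eq:resolution}.
\end{proof}

\subsection{The number of peakons}\label{sec:count}
At large times each peakon has a point of $\supp m(t)$ nearby. So there are at most as many peakons as points in $\supp m(0)$. The next statement therefore completes the proof of Theorem~\ref{thm:main}.

\begin{prop}
If \eqref{eq:resolution} holds with $k<\infty$ peakons, then $\supp m(0)$ has at most $k$ points.
\end{prop}

\begin{proof}
\emph{Step 1: no characteristic $q$ with $N<M$ has $\dot q\to0$.}
Put $\gamma=c_k/4$ and $\eta(t)=\sup_{x\le3\gamma t}u$. Then $\eta\to0$. Let $\chi\in C^1$ be nonincreasing, equal to $1$ up to $\gamma$ and to $0$ from $2\gamma$ on. Put $I(t)=\int\chi(x/t)h\,dx$. By \eqref{eq:resolution}, $I\to0$.

At some point of $[2\gamma t,3\gamma t]$ we have $u^{r-1}\le M/(\gamma t)$. So for large $t$ and $x<2\gamma t$, Proposition~\ref{prop:nu}(b) and Young's inequality give
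\[
u\nu\le2\eta u^r+Cu/t\le\gamma h+Ct^{-r'} .
\]
By \eqref{eq:energy},
\[
\dot I=\frac1t\int|\chi'(x/t)|\Big(\frac xt\,h-u\nu+uK\Big)dx\ge-Ct^{-r'} .
\]
Integrating up to $t=\infty$, we obtain
\begin{equation}\label{eq:cold}
I(t)\le Ct^{-1/(r-1)} .
\end{equation}

Suppose that $N<M$ along $q$ and $\dot q\to0$. By \eqref{eq:mono},
\[
M-(\omega*N)(T,q(T))\ge\tfrac12\big(M-N(T,q(T))\big)\ge e^{-o(T)} .
\]
Let $z(t)=q(T)+3\int_T^t\eta$, so that $z=o(t)$. For large $T$ we have $z\le\gamma t$. By Lemma~\ref{lem:slow}, $\omega*N$ then increases by at most $Ce^{-2\alpha\gamma T}$ along $z$. Fixing a large $T$, we see that $M-(\omega*N)(t,z(t))$ stays above a positive constant.

Now $N-\Psi\to0$ on $x\le3\gamma t$. Since $\Psi_t\ge0$, the integral $\int_{-\infty}^{-D}u^{r-1}$ is small for large $D$, uniformly in $t$. Hence, for some $D$, the integral $\int_{-D}^{z+D}u^{r-1}$ stays above a positive constant for large $t$. The interval has length $o(t)$, so H\"older's inequality gives $t^{1/(r-1)}I(t)\to\infty$. This contradicts \eqref{eq:cold}.

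\emph{Step 2: counting.}
Let $q$ be a characteristic with $0<N<M$. Suppose that $q-x_{j-1}\to-\infty$, which is automatic for $j=1$. For each $D$, the function $w=q-x_j$ satisfies $\dot w=c_j(e^{-|w|}-1)+o(1)$ whenever $w\ge-D$. So $w\to0$ or $w\to-\infty$. By Step 1, the second case cannot occur for all $j\le k$. Thus $q-x_j\to0$ for some $j$.

Along $q$, the functions $u$, $\Psi$ and $N$ converge, and hence so does $v$. Since $K$ is integrable along $q$, the limit of $v$ is $\pm c_j$. We say that $q$ has type $(j,\pm)$. The type $(1,-)$ does not occur, as it would mean that $N\to0$ along $q$.

Let $q'<q$ have the same type. Since $N$ is monotone in $x$, we have $v\to\pm c_j$ uniformly between them. For the sign $+$ their distance would grow exponentially, although it tends to zero. So at most $k$ characteristics have a type $(j,+)$. For the sign $-$, the mass of $(q',q]$ grows exponentially by \eqref{eq:massI}, so it must be zero.

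Therefore, outside a finite set, $N(0,\cdot)$ takes at most $k-1$ values in $(0,M)$. So $m(0)$ consists of at most $k$ atoms.
\end{proof}

\subsection{Stability of the peakon}

\begin{cor}
For $c,\eps>0$ there is $\delta>0$ with the following property. Every solution on $\RR$ with $|M-2J(c)|+|H-\frac2rc^r|\le\delta$ stays $\eps$-close in $W^{1,r}$ to the translates of $ce^{-|x|}$, and its speeds satisfy $|c_1-c|+\sum_{j\ge2}c_j^r\le\eps$.
\end{cor}

\begin{proof}
Let $u_n\in\cP$ have masses and energies converging to those of the peakon, and translate their maxima to $0$. From $r'H\le M\max u$ we get $\liminf u_n(0)\ge c$. By Lemma~\ref{lem:state}, every limit is $ce^{-|x|}$, and by Lemma~\ref{lem:cpt} the convergence is strong. This proves the first claim. The second follows from $r'H/M\le c_1\le(rH/2)^{1/r}$ and the formula for $H$.
\end{proof}

\section{Inelastic collisions}
In this section we compare the speeds $c_j^+$ as $t\to+\infty$ with the speeds $c_j^-$ as $t\to-\infty$, both in decreasing order. For $r=2$ they agree, because they are determined by a conserved spectrum \cite{BSS,ET}. For two peakons they agree for every $r$, by conservation of mass and energy.

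\subsection{The interaction energy}
Let $m$ be a finite sum of atoms, and consider a gap of length $d$ between two consecutive ones. Stretching the maximizer of $\int w\,dm-\ell(w)$ affinely on the gap shows that $\partial H/\partial d=-K$, where $K$ is the constant value on the gap. As $d\to\infty$, the energy $H=\frac1{r'}\int u\,dm$ tends to the sum of the energies of the two parts, by Lemma~\ref{lem:cpt}. Hence
\begin{equation}\label{eq:split}
H=H_{\rm left}+H_{\rm right}+\int_d^\infty K(d')\,dd' .
\end{equation}

Write $K=\kappa^r/r$. On the gap, $v$ is strictly increasing and $|v|^r=u^r-\kappa^r$. Put
\[
S(y)=\int_1^y(a^r-1)^{-1/r}da=\log y+S_0+o(1)\qquad(y\to\infty).
\]
Then $d\le2S(U/\kappa)$, so that
\begin{equation}\label{eq:gap}
K\le Ce^{-rd/2}.
\end{equation}

Let $E(p)=\frac2r(J^{-1}(p/2))^r$ be the energy of one atom; then $E'(p)=J^{-1}(p/2)$. Consider two atoms whose masses $p_i$ tend to $k_i>0$ while $d\to\infty$. The values $u_i$ of $u$ at the atoms tend to $\lambda_i=J^{-1}(k_i/2)$, and $d=S(u_1/\kappa)+S(u_2/\kappa)$. By \eqref{eq:split},
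\begin{equation}\label{eq:pair}
H=E(p_1)+E(p_2)+(C_r+o(1))\big(\lambda_1\lambda_2e^{-d}\big)^{r/2},\qquad C_r>0 .
\end{equation}

\subsection{A collision of three peakons}

\begin{thm}\label{thm:inelastic}
For every $r\in(1,\infty)\setminus\{2\}$ there is a solution on $\RR$ whose momentum consists of three atoms and for which $c_1^+\ne c_1^-$.
\end{thm}

\begin{proof}
We split the atom of a peakon into three nearby atoms, and compute the energy of the two that are shed. Let $M=2J(1)$, so that $U=1$. For $W\in[0,M]$ put
\[
V(W)=J^{-1}(J(1)-W),\qquad K_0(W)=\tfrac1r\big(1-|V(W)|^r\big).
\]
Then $K_0'=V$ and $K_0(M-W)=K_0(W)$, and $K_0(W)=W+O(W^2)$ near $0$. Let $\dot w=-K_0(w)$ with $w(0)=M/2$. Then $w(-t)=M-w(t)$, and $w(t)\sim ae^{-t}$ as $t\to\infty$ for some $a>0$.

Denote the atoms by $p_i\delta_{q_i}$, with $q_1<q_2<q_3$. Put $W_1=p_1$, $W_2=p_1+p_2$ and $d_i=q_{i+1}-q_i$. Fix $\tau>0$ and positive numbers $k_1\ne k_2$, and take a solution with $q_3(0)=0$ and
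\[
W_1(0)=w(\tau),\qquad W_2(0)=w(-\tau),\qquad d_i(0)=\frac{\eps k_i}{K_0(w(\tau))} .
\]
We let $\eps\to0$. Below, $\beta>0$ depends only on $r$, and
\[
a_1=ae^{-\tau},\qquad a_2=ae^{\tau},\qquad\theta=e^{-2\tau}.
\]

\emph{Step 1: $0\le t\le t_1=\frac14\log\frac1\eps$.}
Since $|v|\le1$, we have $q_3-q_1=O(\eps^{3/4})$. The function $u$ is a pure exponential on both sides of $[q_1,q_3]$, and $\int u^{r-1}=M$. So on $[q_1,q_3]$ we have $u=1+O(\eps^{3/4})$ and $\Psi=J(1)+O(\eps^{3/4})$. On the $i$-th gap, therefore, $J(v)=J(1)-W_i+O(\eps^{3/4})$, and \eqref{eq:char} gives
\[
\dot W_i=-K_0(W_i)+O(\eps^{3/4}).
\]
Let $w_1=w(\cdot+\tau)$ and $w_2=w(\cdot-\tau)$. As $K_0$ is $1$-Lipschitz, Gronwall's inequality gives $W_i=w_i+O(\eps^{1/2})$. Hence
\[
\dot d_i/d_i=V(w_i)+O(\eps^\beta)=-\frac{d}{dt}\log K_0(w_i)+O(\eps^\beta).
\]
At time $t_1$ we obtain
\[
W_i\sim a_ie^{-t_1},\qquad d_i\sim\eps e^{t_1}k_i/a_i,\qquad q_i=t_1+o(1).
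\]

\emph{Step 2: $t_1\le t\le t_2=A\log\frac1\eps$, where $(A-1)r/2>r'$.}
For all $t\ge t_1$ we have $W_2=O(\eps^{1/4})$. By \eqref{eq:RL}, $u-v=O(\eps^\beta)$ on $x<q_3$. Also $2J(u(q_3))\ge p_3$, so $\dot q_3=1-O(\eps^{1/4})$. Put $z_i=e^{-q_i}$. For $i=1,2$,
\[
\frac{d}{dt}(z_i-z_{i+1})=\int_{q_i}^{q_{i+1}}(v-u)e^{-x}dx,\qquad
\frac{d}{dt}\log\frac{p_i}{z_i}=(u-\hat v)(q_i).
\]
So $z_i-z_{i+1}$ and $p_i/z_i$ change by factors $1+o(1)$ on $[t_1,t_2]$. By Step 1,
\[
z_i-z_{i+1}\sim\eps k_i/a_i,\qquad p_1/z_1\to a_1,\qquad p_2/z_2\to a_2-a_1 .
\]
Since $z_3(t_2)\sim\eps^A$, at time $t_2$ we have $e^{-d_2}=O(\eps^{A-1})$ and
\begin{equation}\label{eq:out}
\frac{p_1}{\eps}\to k_1+\theta k_2,\qquad\frac{p_2}{\eps}\to(1-\theta)k_2,\qquad e^{-d_1}\to\frac{\theta k_2}{k_1+\theta k_2}.
\end{equation}

\emph{Step 3: $t\ge t_2$.}
From $|v|\le u$ and $\int u^{r-1}=M$ we get
\[
J(u(q_2))\le M-J(u(q_3))\big(2-e^{-(r-1)d_2}\big).
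\]
So $u(q_2)$ is small as long as $d_2$ is large, and hence $\dot d_2\ge\frac12$ for all $t\ge t_2$. By \eqref{eq:gap} and the choice of $A$, the mass $p_3$ changes by $o(\eps^{r'})$ after time $t_2$. Its limit is $2J(c_1^+)$.

Let $G(k_1,k_2)$ be the energy of two atoms whose masses and distance are given by the limits in \eqref{eq:out}. The energy is homogeneous of degree $r'$ in the momentum. So \eqref{eq:split} and \eqref{eq:gap}, applied at time $t_2$, yield
\[
H-\tfrac2r(c_1^+)^r=\eps^{r'}\big(G(k_1,k_2)+o(1)\big).
\]

\emph{Step 4: reversing time.}
Up to a translation, the solution $u(-t,-x)$ has initial data of the same form, with $k_1$ and $k_2$ interchanged. Therefore
\[
H-\tfrac2r(c_1^-)^r=\eps^{r'}\big(G(k_2,k_1)+o(1)\big).
\]
By \eqref{eq:pair}, as $\theta\to0$,
\begin{multline*}
G(k_1,k_2)-G(k_2,k_1)=\theta(k_1+k_2)(\lambda_1-\lambda_2)+O(\theta^2)\\
+C_r(\lambda_1\lambda_2\theta)^{r/2}\Big[\Big(\frac{k_2}{k_1}\Big)^{r/2}-\Big(\frac{k_1}{k_2}\Big)^{r/2}+o(1)\Big].
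\end{multline*}
The coefficients of $\theta$ and of $\theta^{r/2}$ are both nonzero. For $r=2$, where $C_2=2$ and $\lambda_i=k_i/2$, the two terms cancel, as they must. For $r\ne2$ they have different orders, so the difference is nonzero for small $\theta$. Fixing such a $\theta$ and then taking $\eps$ small gives $c_1^+\ne c_1^-$.
\end{proof}

\end{document}
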